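\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{The Hurwitz problem for almost every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trans}{Trans}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\autos}{\mathsf{a}}
\newcommand{\translations}{\mathsf{t}}
\newcommand{\sq}{\mathsf{s}}
\newcommand{\genera}{\mathsf{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calV}{\mathcal{V}}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Rema}[equation]{Remark}
\newtheorem*{Notation}{Notation}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}

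\begin{document}

\begin{abstract}
Let $\autos(g)$ be the largest number of automorphisms of a compact Riemann surface of genus $g\geq 2$. Classically, $8(g+1)\leq \autos(g)\leq 84(g-1)$. We determine how $\autos(g)$ behaves for almost every $g$.

The Accola--Maclachlan bound $8(g+1)$ is attained on a set of genera whose natural density exists and lies between $1/8$ and $1/3$. For even $g$, the difference $\autos(g)-8g$ has a discrete limit law. For odd $g$, a larger explicit lower bound holds and is attained with positive density, the exponent $\log(\autos(g)-8g)/\log g$ follows the arcsine law, and the extremal surfaces are almost always regular origamis.

For abelian differentials, we prove that the lower bound $2(g-1)$ for the maximal number of translations is also attained for a positive proportion of genera.
\end{abstract}

\maketitle

\section{Introduction}

For $g\geq 2$, consider the quantity
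\[
\autos(g)=\max\{|\Aut(X)| \ \mid\ X \text{ is a compact Riemann surface of genus } g\}.
\]
Hurwitz \cite{Hur} proved that $\autos(g)\leq 84(g-1)$. Accola \cite{Acc} and Maclachlan \cite{Mac} proved that $\autos(g)\geq 8(g+1)$. Each inequality is an equality infinitely often.

The Hurwitz problem asks where $\autos(g)$ lies between these bounds. It has been solved in low genus and in special families, such as those where $g-1$ has very few prime factors \cite{Acc,Mac,Kil,BJ}. To our knowledge, these genera form a set of density zero. The problem of describing the genera in which the lower bound is exact, and the values of $\autos(g)$ in the others, was recently recalled in \cite{BGH}.

Boulanger, Guti\'errez-Romo and Lanneau \cite{BGL}, following Schlage-Puchta and Weitze-Schmith\"usen \cite{SW}, studied the analogous quantity $\translations(g)$ for abelian differentials. Here $\Aut(X)$ is replaced by the group $\trans(X,\omega)$ of automorphisms fixing a nonzero holomorphic $1$-form $\omega$. The largest such groups come from \emph{regular origamis}, the normal covers of the square torus with a single branch value.

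This article treats both problems for a typical genus. Throughout, ``density'' means natural density, and ``almost every'' means outside a set of density zero. Our first result is that the classical lower bound is often exact.

\begin{ThmA}[Section~\ref{sec:AM}]\label{A}
The set of $g$ such that $\autos(g)=8(g+1)$ has a density. This density lies strictly between $1/8$ and $1/3$.
\end{ThmA}

The behavior of $\autos(g)$ in general depends on the parity of $g$. In even genus, it is typically within a bounded distance of the lower bound.

\begin{ThmA}[Section~\ref{sec:even}]\label{B}
For each integer $j\geq 1$, the set of even $g$ with $\autos(g)=8(g+j)$ has a density $\delta_j$ relative to the even integers. Moreover,
\[
\sum_{j\geq 1}\delta_j=1\qquad\text{and}\qquad \sum_{j>T}\delta_j=T^{-1/2+o(1)}\quad\text{as } T\to\infty .
\]
\end{ThmA}

In odd genus, $\autos(g)$ is governed by sums of two squares.

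\begin{Notation}
A function on an arithmetic progression has a \emph{discrete limit law} if each of its fibers has a relative density, and these densities add up to $1$.

For odd $g\geq 3$, let $r=r(g)$ be the product of the primes $p\equiv 3\pmod 4$ that divide $g-1$ to an odd power. Define the rational number $\kappa(g)$ by
\[
\autos(g)=\frac{8(r+\kappa(g))}{r}\,(g-1).
\]
\end{Notation}

\begin{ThmA}[Section~\ref{sec:odd}]\label{C}
The following hold for odd genera.
\begin{enumerate}
\item We have $\kappa(g)\geq 1$ for every odd $g\geq 3$.
\item The function $\kappa$ has a discrete limit law, and $\kappa(g)=1$ on a set of positive density.
\item For $0<\alpha<1$, the odd $g$ with $\autos(g)\leq 8g+g^{\alpha}$ have relative density $\frac{2}{\pi}\arcsin\sqrt{\alpha}$.
\item For almost every odd $g$, every genus-$g$ surface $X$ with $\autos(g)$ automorphisms carries a form $\omega$ such that $(X,\omega)$ is a regular origami and $\trans(X,\omega)$ has index $4$ in $\Aut(X)$.
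\end{enumerate}
\end{ThmA}

In particular, $\autos(g)\sim 8g$ along a set of density one. We also find the order of magnitude of the number of exceptions.

\begin{ThmA}[Section~\ref{sec:slopes}]\label{D}
Fix $8<\lambda\leq 24$. Then
\[
|\{2\leq g\leq B \ \mid\ \autos(g)\geq \lambda(g-1)\}|\asymp \frac{B}{\sqrt{\log B}}\qquad\text{as } B\to\infty.
\]
\end{ThmA}

We finally return to abelian differentials. By \cite[Theorem 3.1]{BGL}, we have $\translations(g)=2(g-1)$ if there is no regular origami of genus $g$. Otherwise $\translations(g)=(2(m+1)/m)(g-1)$, where $m$ is the least order of the zeros of such an origami. Let $\genera(\infty)$ and $\genera(m)$ be the corresponding sets of genera. The families in $\genera(\infty)$ found in \cite{BGL} have density zero, and the existence of the density of $\genera(5)$ is suggested there on numerical grounds.

\begin{ThmA}[Section~\ref{sec:trans}]\label{E}
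The set $\genera(\infty)$ has positive lower density. For every finite $m$, the set $\genera(m)$ has a density.
\end{ThmA}

\begin{Rema}
We do not obtain a closed formula for $\autos(g)$ in every genus, nor the exact values of the $\delta_j$. Theorem~\ref{thm:formula} computes $\autos(g)$ from a finite list of groups, outside a set of arbitrarily small upper density. Proposition~\ref{prop:criterion} gives explicit conditions under which $\autos(g)=8(g+1)$ almost always.
\end{Rema}

\subsection{Context and motivations}

\subsubsection*{Actions with a fixed signature}
Larsen \cite{Lar} showed that the genera attaining the upper bound are about as rare as cubes. His work also treats the other signatures with $|G|>24(g-1)$. Young \cite{You}, building on ideas of Tucker, proved that the orders of the finite quotients of any one triangle group have density zero; see also \cite{CVY}. We borrow two ideas from these works. The orders of the nonabelian simple groups are sparse, and a prime dividing a group order exactly once tends to force a metacyclic quotient.

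For a typical genus, however, the extremal signature is $(2,4,n)$ with $n$ large. Actions of this kind occur along arithmetic progressions of genera, as studied by Kulkarni \cite{Kul} and by Conder and Kulkarni \cite{CK}. Our main task is to control all these families at once.

\subsubsection*{Geometric interpretation}
An action of signature $(2,4,n)$ is the rotation group of a tiling of the surface by squares. If the tiling has $k$ vertices, the group has order $8(g-1)+4k$, so we want to maximize $k$. A tiling can be enlarged in two ways. If its graph is bipartite, we may take cyclic covers branched at the vertices, which preserve $k$. If it is a regular origami, we may pull it back by an isogeny of the square torus, which multiplies $k$ by a sum of two squares.

We show that, in most genera, the extremal tilings are obtained from tilings of bounded size by these two operations. The second can be combined with the first only in odd genus. This explains the difference between Theorems~\ref{B} and~\ref{C}.

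\section{Background and preliminaries}

In this section, we fix notation and collect the tools we need. We always write $h=g-1$. The letter $p$ denotes a prime, and $\tau$ is the divisor function.

\subsection{Large groups of automorphisms}\label{sec:signatures}
By Riemann's existence theorem, a finite group $G$ acts in genus $g$ with spherical quotient and signature $(m_1,\dots,m_t)$ if and only if it is generated by elements of orders $m_1,\dots,m_t$ with product $1$, and $2h=|G|(t-2-\sum 1/m_i)$.

We call an action \emph{large} if $|G|>8h$, and \emph{extremal} if $|G|=\autos(g)$. Extremal actions are large. By the Riemann--Hurwitz formula, a large action has spherical quotient, and its signature is $(2,3,n)$ with $n\geq7$, or $(2,4,n)$ with $n\geq5$, or one of the following \emph{sporadic} signatures:
\begin{gather*}
(2,5,n),\ 5\leq n\leq 19;\qquad (2,6,n),\ 6\leq n\leq 11;\qquad (2,7,n),\ 7\leq n\leq 9;\\
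(3,3,n),\ 4\leq n\leq 11;\qquad (3,4,4);\qquad (3,4,5);\qquad (2,2,2,3).
\end{gather*}

\begin{Notation}
A \emph{$(2,4)$-group} is a finite group $G$ with generators $x,y$ of orders $2$ and $4$. We write $z=xy$. Its \emph{type} is $(k,n)$, where $n=\ord(z)$ and $k=|G|/n$. We call it
\begin{itemize}
\item \emph{bipartite} if there is a homomorphism $\epsilon\colon G\to\{\pm1\}$ with $\epsilon(x)=\epsilon(y)=-1$;
\item \emph{toral} if there is a homomorphism $\chi\colon G\to\CC^\times$ with $\chi(x)=-1$ and $\chi(y)=i$.
\end{itemize}
\end{Notation}

If $G$ is bipartite, then $z\in\ker\epsilon$, so $k$ is even. A $(2,4)$-group with $n>4$ acts in the genus given by
\begin{equation}\label{eq:RH}
8h=k(n-4),\qquad\text{that is,}\qquad |G|=8h+4k.
\end{equation}

\subsection{Basic facts about groups}
We use two criteria for a finite group $G$ to have a normal $p$-complement \cite[Theorems 5.13 and 5.26]{Isa}. Burnside's criterion is that a Sylow $p$-subgroup be central in its normalizer. Frobenius' criterion is that $N_G(Y)/C_G(Y)$ be a $p$-group for every $p$-subgroup $Y$.

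The classification of the finite simple groups gives
\begin{equation}\label{eq:simple}
\sum_{S\text{ nonabelian simple}}|S|^{-\theta}<\infty\qquad\text{for } \theta>1/3.
\end{equation}
Indeed, the sum over the alternating and sporadic groups converges. There are boundedly many simple groups of Lie type with given field size $q$ and (twisted) rank $\ell$, and each has order $\gg q^{3\ell}$.

\begin{Lem}\label{lem:index}
Let $G=G_0\geq\dots\geq G_t=1$ be a subnormal series of a finite group, and let $H\leq G$. Let $H_i$ be the image of $H\cap G_i$ in $G_i/G_{i+1}$. Then $(G:H)=\prod_i(G_i/G_{i+1}:H_i)$.
\end{Lem}
\begin{proof}
We have $H_i\simeq (H\cap G_i)/(H\cap G_{i+1})$, so $|H|=\prod_i|H_i|$.
\end{proof}

\begin{Lem}\label{lem:normal}
Let $W\triangleleft G$ and let $P\leq G$ have prime order $p>|W|$. If $PW\triangleleft G$, then $P\triangleleft G$.
\end{Lem}
\begin{proof}
The orbits of $P$ on $W$ have size $1$ or $p$, so $P$ centralizes $W$. Hence $P$ is the only Sylow $p$-subgroup of $PW$.
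\end{proof}

\subsection{Counting integers}
We need the following standard results, in which $U\geq1$.
\begin{enumerate}
\item[(N1)] Fix $\ell\geq 3$. The number of positive integers up to $U$ all of whose prime factors are $1$ modulo $\ell$ is $\asymp U(\log 2U)^{1/\varphi(\ell)-1}$. In particular, it is $\ll U/\sqrt{\log 2U}$. This follows from the Selberg--Delange method \cite[Chapter II.5]{Ten}.
\item[(N2)] Remove one residue class modulo each prime in a set $\mathcal P$. Then the number of positive integers up to $U$ that remain is $\ll U\prod_{p\in\mathcal P,\,p\leq U}(1-1/p)$, with an absolute constant \cite[Theorem 2.2]{HR}.
\item[(N3)] A multiplicative function whose nonzero values are roots of unity of bounded order has a mean value. This is a case of Hal\'asz's theorem \cite[Chapter III.4]{Ten}.
\end{enumerate}

\begin{Lem}\label{lem:approx}
Let $f$ be a function on an arithmetic progression. Suppose that, for every $\eta>0$, it agrees outside a set of relative upper density at most $\eta$ with a finite-valued function whose fibers have densities. Then $f$ has a discrete limit law.
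\end{Lem}
\begin{proof}
The upper and lower relative densities of a fiber differ by at most $2\eta$. Finitely many fibers cover all but a set of relative upper density at most $\eta$. Let $\eta\to0$.
\end{proof}

\section{The order of a large group of automorphisms}

In this section, we split the order of a finite group into a factor lying in a sparse set and a factor explained by affine quotients. We then show that only bipartite $(2,4)$-groups matter for almost every genus.

\begin{Notation}
For a finite group $G$, let $u(G)$ be the product of the primes $p>19$ that divide $|G|$ exactly once and do not divide the order of any nonabelian composition factor. Put $v(G)=|G|/u(G)$. Let $\calV$ be the set of all values of $v(G)$.
\end{Notation}

\begin{Lem}\label{lem:thin}
The series $\sum_{v\in\calV}v^{-\theta}$ converges for $\theta>1/2$. Consequently, for $T\geq1$ and $\eta>0$,
\begin{equation}\label{eq:tail}
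\sum_{v\in\calV,\ v>T}\frac{\tau(v)\sqrt{\log 2v}}{v}\ll_\eta T^{-1/2+\eta}.
\end{equation}
\end{Lem}
\begin{proof}
Let $\sigma$ be the product of the orders of the nonabelian composition factors of $G$. A prime dividing $v(G)/\sigma$ exactly once is at most $19$ or divides $\sigma$. Hence $v(G)=\sigma df$, where $d\mid 19!\,\sigma$ and every prime factor of $f$ divides it at least twice. The sum of $f^{-\theta}$ over all such $f$ converges for $\theta>1/2$. Since $\tau(19!\,\sigma)\ll_\theta\sigma^{\theta-1/2}$, we get from \eqref{eq:simple} that
\[
\sum_{v\in\calV}v^{-\theta}\ll_\theta\sum_\sigma\sigma^{-1/2}\leq\prod_S\bigl(1-|S|^{-1/2}\bigr)^{-1}<\infty .
\]
The bound \eqref{eq:tail} follows because $\tau(v)\sqrt{\log 2v}\ll_\eta v^{\eta/2}$.
\end{proof}

\begin{Lem}\label{lem:affine}
If $p\mid u(G)$, there is a homomorphism $\pi_p\colon G\to\FF_p\rtimes\FF_p^\times$ whose image contains the translations. Its kernel has order prime to $p$.
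\end{Lem}
\begin{proof}
The group $G$ has a chief factor $A/M$ of order $p$. Let $C$ be its centralizer, so that $G/C$ embeds in $\FF_p^\times$. A Sylow $p$-subgroup $P$ of $G$ lies in $A\leq C$ and maps isomorphically onto $A/M$. Thus an element of $C$ that normalizes $P$ centralizes it.

By Burnside's criterion, $C$ has a normal $p$-complement $D$. It is normal in $G$ and contains $M$, so $C/D\simeq A/M$ as $G$-modules. The Schur--Zassenhaus theorem now gives $G/D\simeq\FF_p\rtimes(G/C)$.
\end{proof}

\begin{Lem}\label{lem:primes}
Let $p\mid u(G)$.
\begin{enumerate}
\item If $G$ is a $(2,4)$-group of type $(k,n)$, then either $p\mid n$ and $G$ is bipartite, or $p\mid k$, $p\equiv1\pmod 4$ and $G$ is toral.
\item If $G$ acts with signature $(2,3,n)$ or with a sporadic signature, then $p$ divides no entry of the signature. Moreover, $p\equiv1\pmod \ell$ for some $\ell\in\{3,5,7\}$ depending only on the signature.
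\end{enumerate}
\end{Lem}
\begin{proof}
First suppose that $G=\langle x,y\rangle$, with $x,y$ of orders prime to $p$, and let $n=\ord(xy)$. Let $\alpha,\beta\in\FF_p^\times$ be the linear parts of $\pi_p(x),\pi_p(y)$. None of $x$, $y$, $xy$ lies in $\ker\pi_p$, since otherwise the image would be cyclic of order prime to $p$. Therefore $\alpha,\beta\neq1$. Moreover, $p\mid n$ if and only if $\pi_p(xy)$ is a translation, that is, if and only if $\alpha\beta=1$.

For a $(2,4)$-group we have $\alpha=-1$, and either $\beta=-1$ or $\beta^2=-1$. This gives (1).

For $(2,3,n)$, we have $\alpha=-1$ and $\beta$ has order $3$, so $p\nmid n$ and $p\equiv1\pmod 3$. The entries of the sporadic signatures are smaller than $p$. For $(2,5,n)$ and $(2,7,n)$, the order of $\beta$ is $5$ and $7$, respectively. For $(2,6,n)$ we have $\beta\neq\pm1$, so its order is divisible by $3$. If the first entry is $3$, then $\alpha$ has order $3$.

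Finally, no such $p$ exists for $(2,2,2,3)$. The linear part of the last generator is both a sign and a cube root of unity, so this generator lies in $\ker\pi_p$. The linear parts of the three involutions then have product $1$, so one of them lies in $\ker\pi_p$ too. The image would have order at most $2$.
\end{proof}

We call a genus \emph{exceptional} if it admits a large action that is not given by a bipartite $(2,4)$-group.

\begin{Prop}\label{prop:exceptional}
The number of exceptional $g\leq B$ is $O(B/\sqrt{\log B})$.
\end{Prop}
\begin{proof}
Consider such an action, and write $u=u(G)$ and $v=v(G)$. By Lemma~\ref{lem:primes}, the entries of the signature divide $v$. Moreover, all prime factors of $u$ are $1$ modulo some $\ell\in\{3,4,5,7\}$ determined by the signature. Given $v$, there are $O(\tau(v))$ possible signatures. The genus is determined by $v$, the signature, and $u\leq 84B/v$. By (N1), the number of genera is
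\begin{equation}\label{eq:exceptional}
\ll\sum_{v\in\calV,\ v\leq 84B}\frac{\tau(v)\,B}{v\sqrt{\log(168B/v)}}\ll\frac{B}{\sqrt{\log B}}.
\end{equation}
For the last step, split the sum at $v=\sqrt B$ and apply Lemma~\ref{lem:thin} to both parts.
\end{proof}

\section{Basic facts about \texorpdfstring{$(2,4)$}{(2,4)}-groups}

In this section, we relate toral groups to origamis, construct the groups we need, and prove Theorem~\ref{D}.

\subsection{Toral groups}

\begin{Lem}\label{lem:origami}
Let $X$ be a surface whose automorphism group $G$ acts as a toral $(2,4)$-group with $n>4$. Then $X$ carries a form $\omega$ such that $(X,\omega)$ is a regular origami and $\trans(X,\omega)=\ker\chi$.
\end{Lem}
\begin{proof}
Let $K=\ker\chi$. The cover $X/K\to X/G$ is cyclic of degree $4$, with ramification indices $2,4,4$. So $X/K$ is a torus with a rotation of order $4$, and is thus the square torus. The cover $X\to X/K$ is branched only over the single point above the third branch value, with index $n/4$. Let $\omega$ be the pullback of the standard form. Since $G/K$ acts on that form by a faithful character, the stabilizer of $\omega$ is $K$.
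\end{proof}

The next lemma is the source of the dependence on parity.

\begin{Lem}\label{lem:parity}
If a $(2,4)$-group with $n>4$ is both bipartite and toral, then its genus is odd.
\end{Lem}
\begin{proof}
The map $(\epsilon,\chi)$ has an image of order $8$, in which $z$ has order $4$. Let $M$ be its kernel. The subgroup $\langle z^4\rangle\leq M$ has order $e=n/4$ and index $k/2$, and \eqref{eq:RH} reads $h=(k/2)(e-1)$.

Suppose that $h$ is odd. Then $k/2$ is odd and $e$ is even, so $\langle z^4\rangle$ contains a nontrivial cyclic Sylow $2$-subgroup of $M$. By Burnside's criterion, $M$ has a normal $2$-complement. Hence it has a unique subgroup $M_0$ of index two, and $z^4\notin M_0$. The commutator subgroup of $G/M_0$ lies in the central subgroup $M/M_0$ of order two. In this quotient, we therefore have $z^4=(xy)^4=x^4y^4[x,y]^{-6}=1$, a contradiction.
\end{proof}

\subsection{Building \texorpdfstring{$(2,4)$}{(2,4)}-groups}
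Let $\sq(h)$ be the largest divisor of $h$ that is a sum of two squares. Thus $h=\sq(h)r$, with $r$ as in the introduction, and
\begin{equation}\label{eq:kappa}
\autos(g)=8h+8\kappa(g)\sq(h)\qquad\text{for odd } g.
\end{equation}
Our lower bound in odd genus comes from branched cyclic covers of regular maps on the torus. Generalizations of these maps are classical; compare \cite{Gar}.

\begin{Prop}\label{prop:lower}
For every odd $g\geq3$, we have $\autos(g)\geq 8h+8\sq(h)$.
\end{Prop}
\begin{proof}
Let $\Gamma$ be the group of isometries of $\CC\times\RR$ generated by
\[
x(\zeta,t)=(1-\zeta,-t)\qquad\text{and}\qquad z(\zeta,t)=(i\zeta,t+1).
\]
Then $x$ and $y=xz$ have orders $2$ and $4$, and $xy=z$. The linear parts form an abelian group of order $8$, and $|\Gamma/\Gamma'|\leq 8$. Hence $\Gamma'$ is the subgroup of translations. It is generated by the conjugates of $[x,z]$, which are the translations by the eight vectors $(\pm1\pm i,\pm2)$. So it contains $2\ZZ[i]\times4\ZZ$ with index two.

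Since $h$ is even, so is $\sq(h)$, and we can write $\sq(h)=2|\beta|^2$ with $\beta\in\ZZ[i]$. The lattice $\Lambda=2\beta\ZZ[i]\times4(r+1)\ZZ$ is normal in $\Gamma$, of index $16|\beta|^2(r+1)$. The order of $z$ modulo $\Lambda$ is $4(r+1)$. Thus $\Gamma/\Lambda$ is a $(2,4)$-group of type $(2\sq(h),4(r+1))$, and we conclude by \eqref{eq:RH}.
\end{proof}

\begin{Lem}\label{lem:ring}
Let $G_0=\langle x_0,y_0\rangle$ be finite and let $n_0=\ord(x_0y_0)$. Let $R$ be a finite commutative ring of order prime to $|G_0|$. Let $\psi\colon G_0\to R^\times$ be a homomorphism whose image generates the ring $R$. Assume that $\psi(x_0)-1$ and $\psi(y_0)-1$ are units.

Then $x=(1,x_0)$ and $y=(0,y_0)$ generate $R\rtimes_\psi G_0$ and have the same orders as $x_0$ and $y_0$. The order of $xy$ is $n_0$ times the additive order of $\sum_{j=0}^{n_0-1}\psi(x_0y_0)^j$.
\end{Lem}
\begin{proof}
The orders are obtained by summing geometric series. The semidirect product acts on $R$ by affine maps, and $[x,y]$ acts as the translation by the unit $1-\psi(y_0)$. Its conjugates under $\langle x,y\rangle$ generate all translations. Hence the order of $\langle x,y\rangle$ is divisible by $|R|$. It is also divisible by $|G_0|$.
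\end{proof}

\begin{Cor}\label{cor:extend}
Let $G_0$ be a bipartite $(2,4)$-group of type $(k_0,n_0)$, and let $b,c\geq1$ be prime to $|G_0|$. If $b>1$, assume that $G_0$ is toral and that all prime factors of $b$ are $1$ modulo $4$. Then there is a bipartite $(2,4)$-group of type $(k_0b,n_0c)$.
\end{Cor}
\begin{proof}
Take $R=\ZZ/b\ZZ\times\ZZ/c\ZZ$ and $\psi=(\chi,\epsilon)$, where $i$ is read as a square root of $-1$ modulo $b$. The first coordinate is omitted if $b=1$. Since $bc$ is odd and $\psi(y_0^2)=(-1,1)$, the hypotheses of Lemma~\ref{lem:ring} hold. The sum in that lemma equals $(0,n_0)$, which has additive order $c$.
\end{proof}

Conversely, every bipartite group with small $v(G)$ has the same type as an extension of a group of bounded order.

\begin{Lem}\label{lem:reduce}
Let $G$ be a bipartite $(2,4)$-group of type $(k,n)$, and let $T\geq v(G)$ be an integer. Let $b$ and $c$ be the largest divisors of $k$ and $n$ with no prime factor at most $T$. Then $G$ has a quotient that is a bipartite $(2,4)$-group of type $(k/b,n/c)$ and of order dividing $(T!)^2$. If $b>1$, then $G$ and this quotient are toral.
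\end{Lem}
\begin{proof}
For $p\mid u(G)$, the group $\pi_p(G')$ is the group of translations of $\FF_p$. Let $W$ be the intersection of $G'$ with the kernels of all these $\pi_p$. Then $G'/W$ is cyclic of order $u(G)$, so $|W|\leq v(G)$.

Each prime $p>T$ dividing $|G|$ divides $u(G)$. If $P$ is a Sylow $p$-subgroup, then $PW/W$ is characteristic in $G'/W$, so $P\triangleleft G$ by Lemma~\ref{lem:normal}. The product $Z$ of these subgroups is a normal Hall subgroup of odd order $bc$. Thus $G/Z$ is a $(2,4)$-group of the stated type, and its order divides $v(G)\prod_{p\leq T}p$. The map $\epsilon$ factors through $G/Z$, and so does $\chi$ if it exists. If $b>1$, then $\chi$ exists by Lemma~\ref{lem:primes}.
\end{proof}

\subsection{Proof of Theorem~\ref{D}}\label{sec:slopes}
For the upper bound, Proposition~\ref{prop:exceptional} reduces us to $(2,4)$-groups. The inequality $|G|=8hn/(n-4)\geq\lambda h$ bounds $n$ in terms of $\lambda$. By Lemma~\ref{lem:primes}, $u(G)$ is a divisor of $n$ times a product of primes congruent to $1$ modulo $4$. Hence the estimate \eqref{eq:exceptional} applies again, with a constant depending on $\lambda$.

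For the lower bound, let $G_0=\mathrm S_4\times\ZZ/3\ZZ$. It is generated by $x_0=((12),0)$ and $y_0=((234),1)$, whose product has order $12$. Let $b$ be a product of primes congruent to $1$ modulo $3$, and choose $\rho\in\ZZ/b\ZZ$ with $\rho^2+\rho+1=0$. Apply Lemma~\ref{lem:ring} with $R=\ZZ/b\ZZ$, $\psi(x_0)=-1$ and $\psi(y_0)=\rho$. We get an action of signature $(2,3,12)$ with $h=3b$ and $|G|=24h$. By (N1), this gives $\gg B/\sqrt{\log B}$ genera up to $B$. \qed

\section{The value of \texorpdfstring{$\autos(g)$}{a(g)} for most genera}

In this section, we reduce the computation of $\autos(g)$ to finitely many groups, and then prove Theorems~\ref{B} and~\ref{C}.

\begin{Notation}
Fix an integer $T\geq2$ and put $L=(T!)^2$. We call $g$ \emph{$T$-tame} if it is not exceptional and every extremal group in genus $g$ has $v(G)\leq T$.

For $w\geq1$, let $F(w)$ be the largest $k_0$ for which there is a bipartite $(2,4)$-group of type $(k_0,n_0)$ such that
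\[
k_0n_0\mid L\qquad\text{and}\qquad \frac{8w+4k_0}{k_0n_0}\ \text{ is an integer prime to } L.
\]
Define $F^*(w)$ in the same way, requiring the group to be toral as well. An empty maximum is $0$. Both functions are periodic modulo $L^2$.
\end{Notation}

\begin{Thm}\label{thm:formula}
For every $\eta>0$, the number of $g\leq B$ that are not $T$-tame is
\[
\ll_\eta BT^{-1/2+\eta}+B/\sqrt{\log B}.
\]
Moreover, the following hold for every $T$-tame genus $g$.
\begin{enumerate}
\item If $g$ is even, then $\autos(g)=8h+4F(h)$, and $F(h)$ is even and at most $T$.
\item If $g$ is odd, write $h=bw$, where $b$ is the largest divisor of $h$ whose prime factors all exceed $T$ and are $1$ modulo $4$. Assume that $b>1$. Then every extremal group is toral, $\autos(g)=8h+4bF^*(w)$, and $\sq(w)\mid L$.
\end{enumerate}
\end{Thm}

\begin{proof}
By Proposition~\ref{prop:exceptional}, we may assume that $g$ is not exceptional. Let $G$ be an extremal group, of type $(k,n)$. Put $v=v(G)$ and write $u(G)=u_1u_2$, with $u_1\mid k$ and $u_2\mid n$. Then $k=k_1u_1$ with $k_1\mid v$, and \eqref{eq:RH} becomes
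\begin{equation}\label{eq:shape}
8h=u_1(vu_2-4k_1),\qquad u_1u_2\leq U:=84B/v.
\end{equation}
All prime factors of $u_1$ are $1$ modulo $4$ by Lemma~\ref{lem:primes}. We fix $v\leq 84B$ and $k_1$, and we count the possible pairs $(u_1,u_2)$.

If $g$ is even, then $G$ is not toral by Lemma~\ref{lem:parity}. So $u_1=1$, and there are at most $U$ pairs.

If $g$ is odd, we use extremality. Proposition~\ref{prop:lower} gives $k\geq2\sq(h)=2u_1\sq(h/u_1)$, so
\begin{equation}\label{eq:small}
\sq(h/u_1)\leq k_1/2\leq v.
\end{equation}
Therefore $vu_2-4k_1=8h/u_1$ has no prime factor $p>v$ with $p\equiv1\pmod4$. This excludes one residue class of $u_2$ modulo each such prime. By (N2) and Mertens' theorem for progressions, the number of admissible $u_2\leq U/u_1$ is
\[
\ll \frac{U}{u_1}\sqrt{\frac{\log 2v}{\log(2U/u_1)}}.
\]
We sum over $2^j\leq u_1<2^{j+1}$ using (N1), and then over $0\leq j\leq J=\lfloor\log_2U\rfloor$. The number of pairs is
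\[
\ll U\sqrt{\log2v}\,\sum_{j=0}^{J}\frac1{\sqrt{(j+1)(J-j+1)}}\ll U\sqrt{\log 2v}.
\]

In both cases, we now sum over $k_1\mid v$ and over $v\in\calV$ with $v>T$. The first assertion follows from \eqref{eq:tail}.

\medbreak

Assume now that $g$ is $T$-tame. If $g$ is even, then $k=k_1\leq T$; we set $b=1$ and $w=h$. If $g$ is odd, take $b$ and $w$ as in (2). Then \eqref{eq:small} shows that $b$ is the product of the prime factors of $u_1$ exceeding $T$. It also shows that $\sq(w)=(u_1/b)\,\sq(h/u_1)$ is a product of two divisors of $T!$, so $\sq(w)\mid L$.

In either case, $b$ is the number appearing in Lemma~\ref{lem:reduce}. That lemma gives a bipartite group of type $(k_0,n_0)$, with $k_0n_0\mid L$, such that $k=k_0b$ and $n=n_0c$ for some $c$ prime to $L$. If $b>1$, this group and $G$ are toral. Equation \eqref{eq:RH} reads $8w+4k_0=k_0n_0c$. Hence $k\leq F(h)$ in case (1), and $k\leq bF^*(w)$ in case (2).

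Conversely, apply Corollary~\ref{cor:extend} to a group attaining the maximum $F(h)$ or $F^*(w)$, with $c=(8w+4k_0)/(k_0n_0)$. The resulting group acts in genus $g$, which gives the reverse inequalities.
\end{proof}

\subsection{Even genus}\label{sec:even}

\begin{proof}[Proof of Theorem~\ref{B}]
On the even $T$-tame genera, $\autos(g)/8-g$ equals the periodic function $F(h)/2-1$, and is an integer between $1$ and $T$. By Theorem~\ref{thm:formula} and Lemma~\ref{lem:approx}, the $\delta_j$ exist, add up to $1$, and satisfy $\sum_{j>T}\delta_j\ll_\eta T^{-1/2+\eta}$.

It remains to bound the tail from below. The dihedral group of order $8$ is a bipartite $(2,4)$-group of type $(4,2)$. Corollary~\ref{cor:extend} gives one of type $(4,6)$, which has order $24$ and acts on a surface $X$ of genus two. By the Hodge decomposition, $H_1(X,\CC)$ is a sum of two invariant planes.

Let $p\equiv1\pmod{24}$. Then $\FF_p$ is a splitting field of characteristic prime to the group order, so $H_1(X,\FF_p)$ is also a sum of two invariant planes. The action therefore lifts to an unramified cover of degree $p^2$, giving a bipartite group of type $(4p^2,6)$. A second use of Corollary~\ref{cor:extend} shows that
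\begin{equation}\label{eq:family}
\autos(g)\geq8(g+2p^2-1)\qquad\text{if } h=p^2(3c-2)\text{ with } \gcd(c,6p)=1.
\end{equation}
These $h$ are odd and have density at least $1/(10p^2)$. The sets attached to two distinct primes $p,p'$ meet in density at most $(pp')^{-2}$. Their union over $\sqrt T<p\leq2\sqrt T$ thus has density $\gg T^{-1/2}/\log T$ for large $T$.
\end{proof}

\subsection{Odd genus}\label{sec:odd}

\begin{proof}[Proof of Theorem~\ref{C}]
Part (1) is Proposition~\ref{prop:lower}. For fixed $T$, we have $b>1$ in Theorem~\ref{thm:formula} for almost every $h$, by (N2). Letting $T\to\infty$ and applying Lemma~\ref{lem:origami}, we obtain (4).

We now prove (2). Let $g$ be odd and $T$-tame, with $b>1$. We have $\sq(h)=b\,\sq(w)$, and $\sq(w)=\sq(\gcd(w,L))$ because $\sq(w)\mid L$. By \eqref{eq:kappa},
\begin{equation}\label{eq:kappaF}
\kappa(g)=\frac{F^*(w)}{2\,\sq(\gcd(w,L))},
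\end{equation}
which depends only on $w$ modulo $L^2$. Note that $w$ and $h$ have the same parity. By Lemma~\ref{lem:approx}, it suffices to show that the $h$ with $w(h)$ in a given class modulo $L^2$ have a density.

The map $h\mapsto w(h)$ is completely multiplicative. For a Dirichlet character $\psi$ modulo $L^2$, the function $\psi(w(h))$ vanishes exactly when $\gcd(h,L)>1$, and it has a mean value by (N3). Orthogonality gives the claim for the $h$ prime to $L$. In general, write $h=h_1h_2$, where $h_2$ is prime to $L$ and all prime factors of $h_1$ are at most $T$. Then $w(h)=h_1w(h_2)$. We can sum the densities over $h_1$, since $\sum1/h_1$ converges. So $\kappa$ has a discrete limit law.

Suppose, in addition, that $h/2$ is prime to $L$. An extremal group is toral, so $4\mid n$, and $k\mid2h$ by \eqref{eq:RH}. Hence $F^*(w)$ divides $\gcd(2h,L)$, which divides $4$. Since $\sq(w)\geq2$, equation \eqref{eq:kappaF} gives $\kappa(g)\leq1$, and so $\kappa(g)=1$. The $h$ with $h/2$ prime to $L$ have density $\gg1/\log T$. For large $T$, this exceeds the upper density of the genera that are not $T$-tame. This proves (2).

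Finally, we prove (3). Every positive integer is uniquely a product $sr$, where $s$ is a sum of two squares and $r$ is a squarefree product of primes congruent to $3$ modulo $4$. By the Selberg--Delange method, the counting functions of these two sets are asymptotic to $c_1U/\sqrt{\log U}$ and $c_2U/\sqrt{\log U}$. Their Dirichlet series multiply to the Riemann zeta function, so $c_1c_2\Gamma(1/2)^2=1$. By partial summation,
\[
|\{h\leq B\ \mid\ \sq(h)\leq B^\alpha\}|\sim\sum_{s\leq B^\alpha}\frac{c_2B}{s\sqrt{\log(B/s)}}\sim\frac B\pi\int_0^\alpha\frac{\mathrm dt}{\sqrt{t(1-t)}}=\frac{2B}{\pi}\arcsin\sqrt\alpha .
\]
The same law holds among even $h$, since $\sq(2h)=2\sq(h)$. By (1) and (2), $\log\kappa(g)=o(\log g)$ for almost every odd $g$. Also, $\log g\sim\log B$ for almost every $g\leq B$. Since the limit is continuous in $\alpha$, part (3) follows from \eqref{eq:kappa}.
\end{proof}

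\section{The genera attaining the Accola--Maclachlan bound}\label{sec:AM}

In this section, we prove Theorem~\ref{A} by means of an explicit criterion. For a prime $q\geq11$ with $q\equiv\pm3\pmod8$, choose the sign so that $3\nmid q\pm1$, and let $d_q$ be the odd part of $q(q\pm1)$.

\begin{Prop}\label{prop:criterion}
Let $g$ be a genus that is not exceptional. Assume that:
\begin{enumerate}
\item $h$ is squarefree and $h\equiv1\pmod6$;
\item no divisor $a>1$ of $h$ satisfies $h/a\equiv-2\pmod a$; and
\item $h$ is not divisible by any $d_q$.
\end{enumerate}
Then $\autos(g)=8(g+1)$.
\end{Prop}

\begin{proof}
Otherwise, a bipartite $(2,4)$-group $G$ of type $(k,n)$ with $k>4$ acts in genus $g$. Put $H=\langle z\rangle$ and $G_+=\ker\epsilon$. By \eqref{eq:RH},
\[
k=2^ja\quad\text{and}\quad n=4+2^{3-j}h/a,\qquad\text{with } a\mid h \text{ and } j\in\{1,2,3\}.
\]
If $j=1$, then $H$ has odd index in $G_+$, so the Sylow $2$-subgroups of $G_+$ are cyclic. If $j\geq2$, they have order $4$.

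By Lemma~\ref{lem:parity}, $G$ is not toral. It therefore has no linear character $\psi$ of order $4$, since one of $\psi^{\pm1}$, $\epsilon\psi^{\pm1}$ would serve as $\chi$. Hence $y^2\in G'$. We distinguish three cases.

\medbreak\noindent\underline{Case 1: $a=1$.}
Then $k=8$, and $n=h+4$ is prime to $6$. The order of $G_+$ is prime to $3$ and its Sylow $2$-subgroups have order $4$, so Burnside's criterion gives it a normal $2$-complement. The quotient of $G$ by this complement has order $8$. But $z$ is trivial in it, so it is generated by $x$. This is impossible.

\medbreak\noindent\underline{Case 2: $a>1$ and $G$ is solvable.}
Let $p\mid a$, so that $p$ divides $k$ exactly once. Apply Lemma~\ref{lem:index} to a chief series. Every chief factor $V$ that is a $p$-group has order $p$ or $p^2$. In the latter case, the image of $H$ in $V$ has order $p$, so $p\mid n$ and $z$ fixes a nonzero vector of $V$.

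Suppose that all these factors have order $p$. Then $G'$ centralizes them, so it has a normal $p$-complement $D$ \cite[Theorem A.13.8]{DH}. Since $y^2\in D$, the group $G/D$ is generated by two elements of order at most $2$. The image of $H$ thus has index at most $2$. As $p\nmid|D|$, this contradicts $p\mid k$.

Hence there is an irreducible factor $V\simeq\FF_p^2$. Neither $x$ nor $y$ acts on it as a scalar, since otherwise a line fixed by $z$ would be invariant. So $x$ has eigenvalues $1,-1$. As $\det(y)^2=1$, the eigenvalues of $y$ are $\pm1$ or $\pm\sqrt{-1}$.

In the first case, $x$ and $y$ act as involutions, so $\langle z\rangle$ is normal in the image of $G$. Its fixed space is then all of $V$, and the image is generated by $x$, contradicting irreducibility. In the second case, $\det(z)=-1$, so $z$ has eigenvalues $1,-1$. The image of $G$ is then dihedral of order $8$, and $z$ has order $2$ in it. Thus $4\mid k$ and $n$ is even, which forces $j=2$.

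Since $p\mid n$ for every $p\mid a$, we find that $a$ divides $n=2(2+h/a)$. This contradicts (2).

\medbreak\noindent\underline{Case 3: $G$ is not solvable.}
A nonabelian simple group has noncyclic Sylow $2$-subgroups. Hence $j\geq2$, and a nonabelian chief factor $S$ of $G$ is simple with Sylow $2$-subgroups of order $4$. By the Gorenstein--Walter theorem \cite{GW}, such a group is isomorphic to $\PSL(2,q)$ for a prime power $q\geq5$ with $q\equiv\pm3\pmod8$.

By Lemma~\ref{lem:index}, $H$ induces a cyclic subgroup $H_S\leq S$ whose index divides $k$. Since $3\nmid k$, it contains a Sylow $3$-subgroup of $S$. In particular, these are cyclic, so $3\nmid q$. The order of an element of $\PSL(2,q)$ divides the characteristic or one of $(q\pm1)/2$. So $|H_S|$ divides whichever of $(q\pm1)/2$ is a multiple of $3$. The index of $H_S$ is therefore divisible by $q(q\pm1)$, where the sign is such that $3\nmid q\pm1$. As $h$ is squarefree, $q$ is prime. If $q\geq11$, this contradicts (3).

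If $q=5$, conjugation gives a map $G\to\Aut(S)\simeq\mathrm S_5$. The image of $G_+$ contains $\mathrm A_5$ and has order not divisible by $8$, so it equals $\mathrm A_5$. The image of $H$ is a cyclic subgroup of $\mathrm A_5$ containing $H_S$, so it has order $3$. The image of $G$ is then a quotient of $\langle x,y\mid x^2=y^4=(xy)^3=1\rangle\simeq\mathrm S_4$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{C}(3), the odd $g$ with $\autos(g)=8(g+1)$ have density zero. By Theorem~\ref{B}, the required density exists and equals $\delta_1/2$.

Accola and Maclachlan showed that $\autos(g)\geq8(g+3)$ when $3\mid g$; see \cite[Section 3]{BJ}. This leaves the classes $g\equiv\pm2\pmod6$. The genera in \eqref{eq:family} lie in these classes and have positive density. Hence $\delta_1/2<1/3$.

For the lower bound, we compute densities relative to the class $h\equiv1\pmod6$. The squarefree $h$ have density $9/\pi^2>0.9118$.

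A given $a$ violates condition (2) of Proposition~\ref{prop:criterion} when $a^2\mid h+2a$. For $a$ prime to $6$, this has relative density $a^{-2}$, and it holds for at most $3B/a^2$ integers $h\leq B$. So the upper density of the $h$ violating (2) is at most
\[
\sum_{a>1,\ \gcd(a,6)=1}a^{-2}=\frac{\pi^2}{9}-1<0.0967.
\]

The values of $d_q$ for $q\leq67$ are
\[
55,\ 91,\ 95,\ 203,\ 703,\ 473,\ 689,\ 1711,\ 1891,\ 1139,
\]
and their reciprocals add up to less than $0.0517$. The other primes $q$ lie in the progressions of difference $8$ starting at $83$ and at $101$. For them we use
\[
\frac1{d_q}\leq\frac4{q(q-1)}\leq\frac12\left(\frac1{q-5}-\frac1{q+3}\right),
\]
which sums to at most $1/156+1/192<0.0117$.

The three conditions thus hold with relative lower density greater than
\[
0.9118-0.0967-0.0517-0.0117>3/4.
\]
By Propositions~\ref{prop:exceptional} and~\ref{prop:criterion}, we get $\delta_1/2>(3/4)/6=1/8$.
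\end{proof}

\section{The densities of \texorpdfstring{$\genera(m)$ and $\genera(\infty)$}{G(m) and G(infinity)}}\label{sec:trans}

In this section, we prove Theorem~\ref{E}. A regular origami of genus $g$ corresponds to a finite group $G=\langle x,y\rangle$ such that $H=\langle[x,y]\rangle$ has order $e$ and index $k$, with
\[
2h=k(e-1).
\]
Its zeros have order $e-1$ \cite[Section 3]{BGL}.

\subsection{The sets \texorpdfstring{$\genera(m)$}{G(m)}}
Fix $m$ and an integer $T>m$. The genus is determined by $e$ and $|G|$, and $|G|\leq4h$. By \eqref{eq:tail}, the genera admitting a regular origami with $e\leq m+1$ and $v(G)>T$ have upper density $O_m(T^{-1/3})$. We discard them.

Now suppose that $e\leq m+1$ and $v(G)\leq T$. If $p\mid u(G)$ and $p\nmid e$, then the translation $\pi_p([x,y])$ is trivial, so $p\nmid|G'|$. Hence $|G'|\leq e\,v(G)\leq T^2$. By Lemma~\ref{lem:normal}, the Sylow subgroups for the primes $p>T^2$ are normal. The quotient $G_0$ of $G$ by their product has order dividing $L'=T!\,(T^2)!$, and $[x,y]$ still has order $e$ in it.

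Conversely, let $b$ be prime to $L'$. Then $(x,1)$ and $(y,0)$ generate $G_0\times\ZZ/b\ZZ$, and their commutator has order $e$. There are finitely many possible groups $G_0$. So, outside the discarded set, the existence of a regular origami with given $e\leq m+1$ is a periodic condition on $h$. The same is then true of membership in $\genera(m)$. By Lemma~\ref{lem:approx}, this set has a density.

\subsection{The set \texorpdfstring{$\genera(\infty)$}{G(infinity)}}
We start with a necessary condition. The use of Frobenius' criterion in its proof follows \cite[Section 4]{BGL}.

\begin{Lem}\label{lem:necessary}
Assume that $h$ is prime to $6$ and that a regular origami of genus $g$ exists. Then one of the following holds:
\begin{enumerate}
\item $2h$ is divisible by the index of a cyclic subgroup of a nonabelian simple group; or
\item $h=kd$, where every prime factor of $2d+1$ is congruent to $0$ or $1$ modulo some prime factor of $k$.
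\end{enumerate}
\end{Lem}
\begin{proof}
If $G$ is not solvable, Lemma~\ref{lem:index} gives (1). Assume that $G$ is solvable.

Suppose first that $k$ is even. Then $k/2$ is prime to $6$ and $e$ is even. By Hall's theorem, all $\{2,3\}$-subgroups of $G$ are conjugate into a Hall subgroup that contains the $\{2,3\}$-part of $H$ with index two. So each of them has a cyclic subgroup of index at most two, and hence a normal Sylow $3$-subgroup. It follows that a $3$-element normalizing a $2$-subgroup $Y$ centralizes it. Moreover, $Y$ is generated by two elements, so it has no automorphism of prime order greater than $3$.

By Frobenius' criterion, $G$ has a normal $2$-complement. The quotient is a $2$-group of order at least $4$. Its commutator subgroup contains the image of $H$, and so has index at most $2$. No such $2$-group exists.

Thus $k$ is odd, $e=2d+1$ and $h=kd$. Let $p\mid e$ with $p\nmid k$. Then $H$ contains a Sylow $p$-subgroup $P$ of $G$. Since $P$ is cyclic and lies in $G'$, there is no normal $p$-complement. By Burnside's criterion, $N_G(P)/C_G(P)$ is nontrivial. Its order divides $k$ because $H\leq C_G(P)$. It also divides $|\Aut(P)|$, and hence $p-1$. This gives (2).
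\end{proof}

We show that (2) is rare by using the normal number of prime factors, in the spirit of Erd\H{o}s and Wagstaff \cite{EW}. Let $f,f_1,f_2$ be multiplicative functions, with $0\leq f\leq2$ on prime powers and $0\leq f_1,f_2\leq1$. Then, for $U\geq2$,
\begin{align}
\sum_{d\leq U}f(d)&\ll U\exp\Bigl(\sum_{p\leq U}\frac{f(p)-1}p\Bigr),\label{eq:one}\\
\sum_{U/2<d\leq U}f_1(d)f_2(2d+1)&\ll U\exp\Bigl(\sum_{p\leq U}\frac{f_1(p)+f_2(p)-2}p\Bigr),\label{eq:two}
\end{align}
with absolute constants. See \cite[Theorem III.3.5]{Ten} and \cite[Theorem 1]{NT}.

Call an integer \emph{rough} if it has no prime factor at most $T$. The rough integers have density $\asymp1/\log T$. The following proposition therefore completes the proof of Theorem~\ref{E}.

\begin{Prop}
For large $T$, the rough $h$ with $h+1\notin\genera(\infty)$ have upper density $O((\log T)^{-1-1/60})$.
\end{Prop}
\begin{proof}
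We count rough $h\leq B$, with $B$ large in terms of $T$. We first discard three sets.

The first consists of the $h$ satisfying Lemma~\ref{lem:necessary}(1). By Lucchini's theorem \cite[Theorem 2.20]{Isa}, the index $t$ of a cyclic subgroup of a nonabelian simple group $S$ exceeds $|S|^{1/2}$. If $t\mid2h$, then also $t>T$. By \eqref{eq:simple}, the number of these $h$ is
\[
\ll BT^{-1/4}\sum_S\tau(|S|)\,|S|^{-3/8}\ll BT^{-1/4}.
\]

The second consists of the $h$ that are not squarefree or satisfy $\sum_{p\mid h}1/p>T^{-1/2}$. Since $\sum_{p>T}p^{-2}\leq1/T$, there are $O(BT^{-1/2})$ of them.

For the third, let $\nu(h,D)$ be the number of primes $p\leq D$ dividing $h$. We discard $h$ if $\nu(h,D)>\frac65\log\log D+2$ for some $D\geq T$. In that case, $\nu(h,\exp(\exp j))>6j/5$ for some integer $j\geq\log\log T$. By \eqref{eq:one}, the sum of $(6/5)^{\nu(h,\exp(\exp j))}$ over the rough $h\leq B$ is $\ll B\exp(j/5)/\log T$. Since $\frac65\log\frac65-\frac15>\frac1{60}$, summing over $j$ shows that this set has $O(B(\log T)^{-1-1/60})$ elements.

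\medbreak

It remains to count the other $h=kd$ satisfying Lemma~\ref{lem:necessary}(2). That condition forces $k>1$ and $d>1$, so $k,d>T$. Let $D$ be the power of two with $D/2<d\leq D$, and put $K=2B/D$, so that $k\leq K$. As $h$ is squarefree and $\frac65\log2<0.84$, we have
\begin{equation}\label{eq:weight}
1\leq4(\log D)^{0.84}\,2^{-\nu(d,D)}\,2^{-\nu(k,D)}.
\end{equation}

Fix $D$ and $k$. Let $\mathcal P$ be the set of primes congruent to $0$ or $1$ modulo some prime $q\mid k$. The Brun--Titchmarsh inequality gives
\[
\sum_{p\in\mathcal P,\ p\leq D}\frac1p\ll\sum_{q\mid k}\frac{\log\log D}{q}\leq T^{-1/2}\log\log D.
\]
For large $T$, the left side is thus at most $0.01\log\log D$. Let $f_1(d)=2^{-\nu(d,D)}$ for rough $d$, and $f_1(d)=0$ otherwise. Let $f_2$ be the indicator function of the integers whose prime factors all lie in $\mathcal P$. By \eqref{eq:two} and \eqref{eq:one},
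\begin{align*}
\sum_{D/2<d\leq D}f_1(d)f_2(2d+1)&\ll D(\log D)^{-1.49}(\log T)^{-1/2},\\
\sum_{k\leq K}f_1(k)&\ll K(\log\min(D,K))^{-1/2}(\log T)^{-1/2}.
\end{align*}
The first bound is uniform in $k$. By \eqref{eq:weight}, the number of $h$ attached to $D$ is
\[
\ll\frac B{\log T}\,(\log D)^{-0.65}\,(\log\min(D,K))^{-1/2}.
\]
The powers of two with $T<D\leq K$ contribute $O(B(\log T)^{-1.15})$ in total. Those with $D>K$ contribute $O(B(\log B)^{-0.15})$, which is $o(B)$.
\end{proof}

\end{document}
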